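\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\Large Exact controllability of the Ricci flow by a scalar control}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent Abstract. We study the Ricci flow on a closed manifold of dimension at least three, with a single real function acting as a control on the conformal factor. We prove that any smooth metric can be steered exactly to any other one, up to a diffeomorphism, in an arbitrarily short time and along a smooth trajectory. When the control is confined to an arbitrary open set, we prove local exact controllability to every Ricci flow. The linearized system is in general not controllable, and the missing directions are generated by rapid oscillations of the conformal factor. As a consequence, no nonconstant locally Lipschitz conformal invariant is monotone along all Ricci flows.

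\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n\geq 3$. We consider Hamilton's Ricci flow \cite{Ham} on $M$ with a source proportional to the metric,
\begin{equation}
\partial_t g=-2\Ric(g)+u\,g,\quad\text{in }(0,T)\times M, \tag{1.1}
\end{equation}
together with the initial condition
\begin{equation}
g(0)=g_0,\quad\text{in }M. \tag{1.2}
\end{equation}
The state $g$ has $n(n+1)/2$ components, while the control $u=u(t,x)$ is one real function. It changes the local scale of the metric and has no direct effect on the conformal class. The volume normalized Ricci flow and Fischer's conformal Ricci flow \cite{Fis} correspond to particular feedback laws for $u$.

Our purpose is to decide which metrics can be reached by a suitable choice of $u$. Since the Ricci flow is invariant under diffeomorphisms, we identify isometric final states and ask for
\begin{equation}
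g(T)=\Psi^*g_1, \tag{1.3}
\end{equation}
where $g_1$ is prescribed and $\Psi$ is a diffeomorphism.

Controllability of geometric evolution equations has been studied mainly for equations of maps. We refer to \cite{Liu}, \cite{CX} for the harmonic map heat flow, to \cite{Xia} for the control of its blow-up, and to \cite{CKX} for wave maps. Coron and Xiang \cite{CX} ask whether small-time global controllability holds for their model, and what happens for more complicated geometric models. Sritharan \cite{Sri} raises the question of steering for a list of flows that includes the Ricci flow, for which he considers conformal controls on surfaces and homothetic perturbations in any dimension. To our knowledge, no controllability theorem, approximate or exact, was available for the Ricci flow in dimension $n\geq3$.

The problem cannot be solved by linearization. At an Einstein metric, the Lichnerowicz Laplacian preserves the infinite dimensional space of transverse traceless tensors. This space is orthogonal to the directions $ug$ and to the orbit of the diffeomorphism group (see \cite{Bes}). The linearized control therefore has no influence on these modes, some of which may be unstable. Moreover, the flow is parabolic up to gauge and may become singular before time $T$, so one would not expect arbitrary smooth metrics to be reachable.

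We generate the missing directions through the nonlinearity. In control theory this principle underlies the method of Agrachev and Sarychev \cite{AS}, the power series and return methods \cite{Cor}, and the one-component control of the Navier--Stokes system by Coron and Lissy \cite{CLi}. Our mechanism combines the decomposition and corrugations of Nash \cite{Nas} with averaging in time. Related quadratic effects of oscillations on curvature appear in \cite{Bur}, \cite{ART}, \cite{Wan}. Exactness is obtained by acting on infinitely many shrinking time intervals, as in the work of Lebeau and Robbiano \cite{LR}.

\subsection{Main results}

\subparagraph{Framework.}
All metrics are Riemannian and of class $C^\infty$. We denote by $\mathrm{Diff}_0(M)$ the group of diffeomorphisms isotopic to the identity. A \textit{trajectory} on a compact interval $I$ is a pair $(g,u)$, smooth on $I\times M$ up to the endpoints of $I$, such that each $g(t)$ is a metric and (1.1) holds. A function is \textit{flat} at a given time if all its derivatives vanish at that time.

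\medskip

\noindent\textbf{Theorem 1.1.} \textit{Let $T>0$ and let $g_0$, $g_1$ be any two metrics on $M$. Then there exist a trajectory $(g,u)$ on $[0,T]$ and $\Psi\in\mathrm{Diff}_0(M)$ satisfying} (1.2) \textit{and} (1.3)\textit{. The control vanishes near $t=0$ and is flat at $t=T$.}

\medskip

For a control confined to a small region we have the following local result.

\medskip

\noindent\textbf{Theorem 1.2.} \textit{Let $\bar g$ be a smooth Ricci flow on $[0,T]\times M$ and let $\omega\subset M$ be open and nonempty. There exists $\delta>0$ such that, for every metric $g_0$ with $\|g_0-\bar g(0)\|_{C^3(M)}\leq\delta$, there are a trajectory $(g,u)$ on $[0,T]$ and $\Psi\in\mathrm{Diff}_0(M)$ with}
\[
u\in C_c^\infty((0,T)\times\omega),\qquad g(0)=g_0,\qquad g(T)=\Psi^*\bar g(T).
\]

Thus every metric close to an Einstein metric, stable or not, can be made exactly Einstein by a scalar control supported in an arbitrarily small ball. The assumption $n\geq3$ is necessary in both theorems. On a surface (1.1) preserves the conformal class, so they fail in positive genus. We do not address global controllability with a localized control.

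Theorem 1.1 also has a consequence for the uncontrolled flow. By a \textit{conformal invariant} we mean a real function on the space of metrics that is unchanged by conformal rescalings and by $\mathrm{Diff}_0(M)$.

\medskip

\noindent\textbf{Corollary 1.3.} \textit{Let $\mathcal F$ be a conformal invariant that is locally Lipschitz with respect to some $C^m$ norm. If $\mathcal F$ is nondecreasing along every Ricci flow on $M$, then $\mathcal F$ is constant.}

\medskip

This applies, with either sign, to the $L^{n/2}$ norm of the Weyl tensor and to the Yamabe constant, whose evolution under the Ricci flow was studied by Chang and Lu \cite{CLu}.

\subsection{Preliminaries and plan of the paper}

We begin with a change of unknowns. Fix a smooth path of metrics $\bar g(t)$, $t\in[0,T]$, called the \textit{reference path}. It need not be a Ricci flow, and we denote its defect by
\[
E=\partial_t\bar g+2\Ric(\bar g).
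\]
For a metric $\gamma$, let $W(\gamma)^k=\gamma^{ij}(\Gamma_{ij}^k(\gamma)-\Gamma_{ij}^k(\bar g))$ be the DeTurck vector field \cite{DeT}. We consider the system
\begin{equation}
\partial_t\gamma=-2p^2\Ric(\gamma)+\Lie_{W(\gamma)}\gamma+2(n-2)\,dp\otimes dp+\mu\gamma, \tag{1.4}
\end{equation}
in which the functions $p>0$ and $\mu$ are the new controls.

\medskip

\noindent\textbf{Lemma 1.4.} \textit{Let $(\gamma,p,\mu)$ be a smooth solution to} (1.4) \textit{on $[t_-,t_+]$. Set}
\begin{align}
X&=W(\gamma)+(n-2)\,p\grad_\gamma p, \tag{1.5}\\
u_0&=\mu+2p\Delta_\gamma p-2(n-1)|dp|_\gamma^2+2p^{-1}(Xp-\partial_tp), \tag{1.6}
\end{align}
\textit{and let $\Psi_t$ be the flow of $-X$ with $\Psi_{t_-}=\mathrm{id}$. Then $g=\Psi_t^*(p^{-2}\gamma)$ and $u=u_0\circ\Psi_t$ form a trajectory.}

\medskip

\noindent\textbf{Proof.} Put $\tilde g=p^{-2}\gamma$. The conformal transformation law gives
\[
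p^2\Ric(\tilde g)=p^2\Ric(\gamma)+(n-2)\,p\operatorname{Hess}_\gamma p+\big(p\Delta_\gamma p-(n-1)|dp|_\gamma^2\big)\gamma .
\]
Since $\Lie_{p\grad_\gamma p}\gamma=2p\operatorname{Hess}_\gamma p+2\,dp\otimes dp$, equation (1.4) can be written as
\[
\partial_t\gamma=-2p^2\Ric(\tilde g)+\Lie_X\gamma+\big(\mu+2p\Delta_\gamma p-2(n-1)|dp|^2_\gamma\big)\gamma .
\]
Substituting $\gamma=p^2\tilde g$, we obtain $\partial_t\tilde g=-2\Ric(\tilde g)+\Lie_X\tilde g+u_0\tilde g$. The pull-back by $\Psi_t$ removes the Lie derivative. \hfill$\square$

\medskip

Next, we write $\gamma=\bar g+h$. The linearization of $-2\Ric(\gamma)+\Lie_{W(\gamma)}\gamma$ at $\bar g(t)$ is the Lichnerowicz Laplacian $L=L(t)$ (see, e.g., \cite{Top}). This is the connection Laplacian of $\bar g(t)$ plus a term of order zero, and it is symmetric in $L^2(\bar g(t))$. Denote by $N(h)$ the remainder in this linearization and set $R(h)=\Ric(\bar g+h)-\Ric(\bar g)$. Then (1.4) is equivalent to
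\begin{equation}
\partial_th-Lh=F(p,\mu)-E+\mu h+N(h)-2(p^2-1)R(h), \tag{1.7}
\end{equation}
where
\begin{equation}
F(p,\mu)=2(n-2)\,dp\otimes dp+\mu\bar g-2(p^2-1)\Ric(\bar g). \tag{1.8}
\end{equation}

The proof consists of the following steps.

(i) Null controllability of the linear system by a tensor valued control $v$, with bounds on all its derivatives, in Proposition 2.1.

(ii) Construction of $p$ and $\mu$ for which $F(p,\mu)$ has nearly the same effect as a given $v$, in Proposition 2.3.

(iii) Solution of the nonlinear system and global approximate controllability, in Propositions 3.1 and 3.2.

(iv) Exact controllability of (1.7), in Theorem 3.3, from which the main results follow.

\subparagraph{Notation.}
Norms are computed with a fixed metric on $M$ and its connection $\nabla$. We write $I=[t_-,t_+]$ for a subinterval of $[0,T]$ and $\|\cdot\|_{C^m}$ for the norm of $C^m(I\times M)$. The parabolic H\"older norm with exponent $1/3$ in space and $1/6$ in time on $I\times M$ is denoted by $\|\cdot\|_I$, and
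\[
\|h\|_{2,I}=\|h\|_I+\|\nabla h\|_I+\|\nabla^2h\|_I .
\]
The norm of $C^{2,1/3}(M)$ is denoted by $|\cdot|_2$, so that $|h(t)|_2\leq\|h\|_{2,I}$ for $t\in I$. Constants $C$, $C_m$ may change from line to line. They may depend on $M$, $T$, $\bar g$ and $\omega$, but never on $I$. Only $C_m$ depends on the integer $m\geq0$.

\subparagraph{Tools.}
We use the standard theory of parabolic systems (see \cite{Eid} and \cite[Ch.~VII]{LSU}) in the following forms.

(T1) Let $\mu_0$ be a smooth function on $[0,T]\times M$ and $L_0=L+\mu_0$. The problem $\partial_ty-L_0y=f$, $y(t_-)=h_0$ has a unique solution, and
\begin{equation}
\|y\|_{2,I}\leq C\big(|h_0|_2+\|f\|_I\big), \tag{1.9}
\end{equation}
with $C$ depending also on $\mu_0$. To see that $C$ is independent of $I$, extend $f$ as a constant in time beyond $t_+$.

(T2) Suppose that $\partial_ty=Ly$ in a backward parabolic cylinder of small radius $r$ with vertex $(t,x)$. Then the derivatives of $y$ of order at most $m$ at $(t,x)$ are bounded by $C_mr^{-2m}$ times the quadratic mean of $y$ over the cylinder.

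(T3) If $h$ and $p-1$ are uniformly small, (1.7) is a strongly parabolic quasilinear system. If in addition $p$, $\mu$ and $h(t_-)$ are smooth, every solution with $\|h\|_{2,I}<\infty$ is smooth on $I\times M$.

The terms $N(h)$ and $R(h)$ are smooth functions of $(t,x,h,\nabla h,\nabla^2h)$ that vanish at $h=0$ to second and first order, respectively. Hence, for $\|h\|_{2,I}$ and $\|h'\|_{2,I}$ below a fixed constant,
\begin{equation}
\begin{aligned}
\|N(h)-N(h')\|_I&\leq C\big(\|h\|_{2,I}+\|h'\|_{2,I}\big)\|h-h'\|_{2,I},\\
\|R(h)-R(h')\|_I&\leq C\|h-h'\|_{2,I}.
\end{aligned} \tag{1.10}
\end{equation}

Finally, the pull-back of a trajectory by a fixed diffeomorphism is a trajectory. Two trajectories on adjacent intervals join smoothly if their metrics agree at the common endpoint and both controls are flat there, because (1.1) determines all time derivatives of $g$ at that point.

\section{Controllability of the linear system}

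In this section we deal with the problem
\begin{equation}
\partial_ty-Ly=v\ \text{ in }I\times M,\qquad y(t_-)=h_0, \tag{2.1}
\end{equation}
where $y$ and $v$ are symmetric $2$-tensors. We first allow an arbitrary $v$, and then replace it by a source of the form (1.8).

\subsection{Null controllability by a tensor valued control}

Let $\tau=t_+-t_-$ and $I'=[t_-+\tau/4,\,t_+-\tau/4]$.

\medskip

\noindent\textbf{Proposition 2.1.} \textit{Let $\omega\subset M$ be open and nonempty. There exist a compact set $\omega'\subset\omega$ and $\beta\geq1$ with the following property. For every $I$ with $\tau\leq1$ and every smooth $h_0$, there is a smooth $v$, supported in $I'\times\omega'$, such that the solution to} (2.1) \textit{satisfies $y(t_+)=0$ and}
\begin{equation}
\|v\|_{C^m}\leq C_mK^{m+1}|h_0|_2\quad\text{\textit{for all }}m\geq0, \tag{2.2}
\end{equation}
\textit{where $K=e^{\beta/\tau}$. If $\omega=M$, the same holds with $\omega'=M$ and $K=1/\tau$.}

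\medskip

\noindent\textbf{Proof.} Let $y^0$ be the solution to (2.1) with $v=0$. By (1.9) and (T2), its $C^m$ norm on $I'\times M$ is at most $C_m\tau^{-m}|h_0|_2$. Choose $\zeta(t)$ equal to $1$ to the left of $I'$ and to $0$ to the right of $I'$, with $\|\zeta\|_{C^m}\leq C_m\tau^{-m}$. If $\omega=M$, it suffices to take $y=\zeta y^0$ and $v=\zeta'y^0$. We treat the general case in two parts.

\subparagraph{Part 1.}
We construct a control in $L^2$. Fix a nonempty open set $\omega_0\Subset\omega$. Let $(\cdot,\cdot)_t$ be the scalar product of $L^2(\bar g(t))$. There is a smooth bundle endomorphism $B$ such that
\[
\frac{d}{dt}(y,z)_t=(\partial_ty,z)_t+(y,\partial_tz+Bz)_t ,
\]
so the adjoint equation is $\partial_tz+Lz+Bz=0$.

Choose finitely many vector fields $Y_i$ that span every tangent space. For a smooth solution $z$ of the adjoint equation, the functions $z_{ij}=z(Y_i,Y_j)$ satisfy
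\[
|(\partial_t+\Delta_{\bar g(t)})z_{ij}|\leq C\sum_{k,l}\big(|z_{kl}|+|\nabla z_{kl}|\big).
\]
We apply Lemma A2 in the Appendix to each $z_{ij}$ on the interval $I'$ and add the inequalities. Fixing $s$ large enough, independently of $I$, we absorb the lower order terms and get
\[
\int_{I'}\!\int_Me^{2\sigma\varphi}\sigma^3|z|^2\leq C\int_{I'}\!\int_{\omega_0}e^{2\sigma\varphi}\sigma^3|z|^2 .
\]
The weight $e^{2\sigma\varphi}\sigma^3$ is at most $C$ everywhere, and at least $e^{-C/\tau}$ on the middle half of $I'$. Together with the backward energy estimate, this gives
\[
\|z(t_-+\tau/4)\|_{L^2}^2\leq e^{C/\tau}\int_{I'}\!\int_{\omega_0}|z|^2 .
\]
By the duality between observability and null controllability (see \cite{Cor}), there is a control $v^1\in L^2$, vanishing outside $I'\times\omega_0$, whose state $y^1$ equals $y^0$ to the left of $I'$, equals $0$ to the right of $I'$, and satisfies
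\[
\sup_{t\in I}\|y^1(t)\|_{L^2}\leq e^{C/\tau}|h_0|_2 .
\]

\subparagraph{Part 2.}
We regularize the control by a cut-off argument, as in \cite{GP}. Take $\vartheta\in C_c^\infty(\omega)$ equal to $1$ near $\overline{\omega_0}$, and set $\omega'=\supp\vartheta$ and
\[
y=(1-\vartheta)y^1+\vartheta\zeta y^0 .
\]
Then $y(t_-)=h_0$, $y(t_+)=0$, and $y$ solves (2.1) with
\[
v=\vartheta\zeta'y^0+[L,\vartheta](y^1-\zeta y^0).
\]
This tensor is supported in $I'\times\omega'$. The commutator has order one and is supported in $\supp d\vartheta$. In a fixed neighborhood of this set, $y^1$ solves the homogeneous equation on all of $I$. Hence $v$ is smooth, and (T2) with $r$ comparable to $\sqrt\tau$ bounds $\|v\|_{C^m}$ by $C_me^{C/\tau}|h_0|_2$ times a power of $1/\tau$ depending on $m$. Every such power is at most $C_me^{1/\tau}$, and (2.2) follows. \hfill$\square$

\subsection{Replacement of the tensor control by an oscillating conformal factor}

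We first estimate the response to a source that oscillates in time faster than the diffusion can act. The operator $L_0$ is the one in (T1), extended to complex tensors.

\medskip

\noindent\textbf{Lemma 2.2.} \textit{Let $k\neq0$ be an integer and $\lambda\geq1$. Let $G$ be a smooth tensor that vanishes near $t_-$ and $t_+$, with $\|G\|_{C^m}\leq B_m\lambda^m$ for all $m$. Then the solution to}
\[
\partial_ty-L_0y=e^{\ii k\lambda^3t}G,\qquad y(t_-)=0,
\]
\textit{satisfies}
\begin{equation}
\|y\|_{2,I}\leq C\lambda^{-1/2},\qquad |y(t_+)|_2\leq C_m\lambda^{-m}\quad\text{\textit{for all }}m. \tag{2.3}
\end{equation}
\textit{The constants may depend on $k$, $\mu_0$ and the sequence $(B_m)$, but not on $\lambda$.}

\medskip

\noindent\textbf{Proof.} Put $\kappa=\ii k\lambda^3$ and $D=L_0-\partial_t$, and define
\[
z_m=e^{\kappa t}\sum_{j=0}^{m-1}\kappa^{-j-1}D^jG,\qquad m\geq1 .
\]
Then $z_m(t_\pm)=0$ and $(\partial_t-L_0)(y-z_m)=\kappa^{-m}e^{\kappa t}D^mG$.

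If $\|H\|_{C^0}\leq A$ and $\|H\|_{C^1}\leq A\lambda$, interpolation gives $\|e^{\kappa t}H\|_I\leq CA\lambda^{1/2}$, since $(\lambda^3)^{1/6}=\lambda^{1/2}$. As $D$ has order two, we deduce from this and from (1.9) that
\[
\|z_1\|_{2,I}\leq C\lambda^{-3+2+1/2},\qquad \|y-z_m\|_{2,I}\leq C_m\lambda^{-3m+2m+1/2}.
\]
The case $m=1$ gives the first bound in (2.3). The second one follows because $z_m(t_+)=0$. \hfill$\square$

\medskip

By Lemma A1 in the Appendix, there are functions $\psi_1,\dots,\psi_J$ on $M$, a number $r_0>0$ and smooth functions $b_k$ such that
\begin{equation}
\bar g(t,x)+S=\sum_{k=1}^Jb_k(t,x,S)^2\,d\psi_k\otimes d\psi_k\qquad\text{whenever }|S|\leq r_0. \tag{2.4}
\end{equation}
Let $v$ be a smooth symmetric tensor on $I\times M$. Let $\chi$ be a smooth function that vanishes near $t_\pm$ and equals $1$ on $\supp v$. Assume that, for some $\eps>0$ and $K\geq1$,
\begin{equation}
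|v|\leq r_0\eps^2,\qquad \|\chi\|_{C^m}+\eps^{-2}\|v\|_{C^m}\leq A_mK^m\quad\text{for all }m. \tag{2.5}
\end{equation}
For $\lambda\geq K^2$ we set
\[
a_k=(n-2)^{-1/2}\chi\,b_k(t,x,\eps^{-2}v),\qquad q=\lambda^{-1}\sum_{k=1}^Ja_k\sin(\lambda\psi_k+k\lambda^3t),
\]
and we define the controls
\begin{equation}
p=1+\eps q,\qquad \mu=-\eps^2\chi^2 . \tag{2.6}
\end{equation}
This is where the assumption $n\geq3$ is used. The functions $p-1$ and $\mu$ are supported in $\supp\chi$.

\medskip

\noindent\textbf{Proposition 2.3.} \textit{The controls} (2.6) \textit{satisfy}
\begin{equation}
\begin{gathered}
\|p-1\|_I\leq C\eps\lambda^{-1/2},\qquad |dp|\leq C\eps,\\
\|p-1\|_{C^m}\leq C_m\eps\lambda^{3m},\qquad \|\mu\|_{C^m}\leq C_m\eps^2K^m .
\end{gathered} \tag{2.7}
\end{equation}
\textit{Moreover, the solution to $\partial_tw-L_0w=F(p,\mu)-v$, $w(t_-)=0$, satisfies}
\begin{align}
\|w\|_{2,I}&\leq C(\eps+\eps^2)\lambda^{-1/2}, \tag{2.8}\\
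|w(t_+)|_2&\leq C\eps^2\lambda^{-1/2}+C_m\eps\lambda^{-m}\quad\text{\textit{for all }}m. \tag{2.9}
\end{align}
\textit{The constants may depend on $\mu_0$ and on the sequence $(A_m)$, but not on $\eps$, $K$, $\lambda$.}

\medskip

\noindent\textbf{Proof.} By (2.5) and the chain rule, $\|a_k\|_{C^m}\leq C_mK^m$, and (2.7) follows. Since $\chi=1$ on $\supp v$, identity (2.4) gives
\begin{equation}
(n-2)\eps^2\sum_ka_k^2\,d\psi_k\otimes d\psi_k+\mu\bar g=\chi^2(\eps^2\bar g+v)-\eps^2\chi^2\bar g=v. \tag{2.10}
\end{equation}

Let us call \textit{oscillatory} a finite sum of terms $e^{\ii k\lambda^3t}G$ with $0<|k|\leq2J$ and with $G$ as in Lemma 2.2. The tensor $q\Ric(\bar g)$ is oscillatory. Furthermore,
\[
dq=\sum_k\operatorname{Re}\big(e^{\ii k\lambda^3t}\xi_k\big),\qquad \xi_k=e^{\ii\lambda\psi_k}\big(a_k\,d\psi_k-\ii\lambda^{-1}da_k\big),
\]
and $\|\xi_k\|_{C^m}\leq C_m\lambda^m$. The time frequencies of the $J$ waves are distinct. Therefore, up to oscillatory terms,
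\[
2\,dq\otimes dq=\sum_k\big(a_k^2\,d\psi_k\otimes d\psi_k+\lambda^{-2}da_k\otimes da_k\big),\qquad 2q^2=\lambda^{-2}\sum_ka_k^2 .
\]
Inserting these expressions and $p^2-1=2\eps q+\eps^2q^2$ in (1.8), and using (2.10), we obtain
\[
F(p,\mu)-v=\eps f_1+\eps^2f_2+\eps^2f_3 .
\]
Here $f_1=-4q\Ric(\bar g)$ and $f_2$ are oscillatory, while
\[
f_3=\lambda^{-2}\sum_k\big((n-2)\,da_k\otimes da_k-a_k^2\Ric(\bar g)\big)
\]
satisfies $\|f_3\|_I\leq C\lambda^{-2}K^3\leq C\lambda^{-1/2}$. We apply Lemma 2.2 to $f_1$ and $f_2$, and (1.9) to $f_3$. This proves (2.8) and (2.9). \hfill$\square$

\medskip

\noindent\textbf{Remark 2.4.} For small $\eps$ the useful term $v$ has size $\eps^2$, while the unwanted term $\eps f_1$ is of first order. By (2.9), the effect of the latter at the final time is smaller than any power of $1/\lambda$. This will allow us to choose frequencies that grow slowly compared with $1/\eps$, and so to obtain a control that is smooth up to $t=T$.

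\section{Controllability of the nonlinear system}

We now return to (1.7), and first compare its solution with that of a linear problem.

\medskip

\noindent\textbf{Proposition 3.1.} \textit{Let $\mu_0$ and $L_0$ be as in} (T1)\textit{. There exist $c_0,C>0$, independent of $I$, with the following property. Let $p$, $\mu$, $h_0$ be smooth, and let $y$ solve}
\begin{equation}
\partial_ty-L_0y=F(p,\mu)-E,\qquad y(t_-)=h_0 . \tag{3.1}
\end{equation}
\textit{Assume that}
\[
\ell:=\|y\|_{2,I}+\|p-1\|_I+\|\mu-\mu_0\|_I\leq c_0 .
\]
\textit{Then $p>0$, and} (1.7) \textit{has a smooth solution on $I$ such that $\bar g+h$ is a path of metrics, $h(t_-)=h_0$, and}
\begin{equation}
\|h-y\|_{2,I}\leq C\ell\,\|y\|_{2,I},\qquad \|h\|_{2,I}\leq2\|y\|_{2,I}. \tag{3.2}
\end{equation}

\noindent\textbf{Proof.} Set $\mathcal G(h)=(\mu-\mu_0)h+N(h)-2(p^2-1)R(h)$. We have $\mathcal G(0)=0$. By (1.10), if $c_0$ is small,
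\[
\|\mathcal G(h)-\mathcal G(h')\|_I\leq C\ell\,\|h-h'\|_{2,I}
\]
on the ball of radius $2\|y\|_{2,I}$ centered at $0$. To each $z$ with $\|z\|_{2,I}\leq\|y\|_{2,I}$ we associate the solution $\tilde z$ of
\[
\partial_t\tilde z-L_0\tilde z=\mathcal G(y+z),\qquad\tilde z(t_-)=0 .
\]
By (1.9), for small $c_0$ this map is a contraction of that set of $z$ into itself, and its fixed point has norm at most $C\ell\|y\|_{2,I}$. Then $h=y+z$ solves (1.7), and it is smooth by (T3). \hfill$\square$

\medskip

\noindent\textbf{Proposition 3.2.} \textit{Let $g_0$, $g_1$ be metrics and let $T,\delta>0$. There is a trajectory on $[0,T]$, with control vanishing near $t=0$ and $t=T$, such that $g(0)=g_0$ and $g(T)=\Psi^*g'$, where $\Psi\in\mathrm{Diff}_0(M)$ and $|g'-g_1|_2\leq\delta$.}

\medskip

\noindent\textbf{Proof.} Let $g^0$ and $g^1$ be the Ricci flows starting from $g_0$ and $g_1$. Choose $s>0$ so small that $g^1$ exists on $[0,s]$ and $|g^1(s)-g_1|_2\leq\delta/2$. The set of metrics is convex, so there is a reference path $\bar g$ equal to $g^0(t)$ near $t=0$ and to $g^1(t-T+s)$ near $t=T$. Its defect $E$ vanishes near both endpoints.

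We take $I=[0,T]$, $v=E$, $K=1$, and a cut-off $\chi(t)$ as in Section 2.2. We fix $\eps$ so large that $|v|\leq r_0\eps^2$, and define $p$ and $\mu$ by (2.6). Since $\mu$ does not depend on $\lambda$, we may choose $\mu_0=\mu$.

The solution to (3.1) with $h_0=0$ is then the tensor $w$ of Proposition 2.3. By (2.7) and (2.8), $\ell\leq C\lambda^{-1/2}$, with $C$ independent of $\lambda$. For large $\lambda$, Proposition 3.1 gives a solution of (1.7) with $h(0)=0$ and $|h(T)|_2\leq\delta/2$. We conclude by Lemma 1.4, with $g'=\bar g(T)+h(T)$. \hfill$\square$

\medskip

The next theorem passes from approximate to exact controllability. It covers two situations:

(A) $\omega=M$ and $E$ is flat at $t=T$;

(B) $\omega$ is an arbitrary nonempty open set and $E=0$.

\medskip

\noindent\textbf{Theorem 3.3.} \textit{Assume} (A) \textit{or} (B)\textit{. There is a compact set $\omega''\subset\omega$ such that, for every $d>0$, one can find $t_*\in(0,T)$ and $\delta_*>0$ with the following property. For every smooth $h_*$ with $|h_*|_2\leq\delta_*$, system} (1.7) \textit{has a smooth solution $(h,p,\mu)$ on $[t_*,T]\times M$ with}
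\[
h(t_*)=h_*,\qquad h(T)=0 .
\]
\textit{The functions $p-1$ and $\mu$ vanish outside $\omega''$, vanish near $t=t_*$, and are flat at $t=T$. The vector field} (1.5) \textit{satisfies $\int_{t_*}^T\sup_M|X|\,dt\leq d$.}

\medskip

\noindent\textbf{Proof.} For all $j$ so large that $t_j>0$, set
\[
t_j=T-\sum_{i\geq j}i^{-2},\qquad I_j=[t_j,t_{j+1}],\qquad e_j=\|E\|_{I_j}.
\]
Let $K_j$ be the number given by Proposition 2.1 for $I_j$. Thus $K_j=j^2$ in case (A) and $K_j=e^{\beta j^2}$ in case (B). Since $T-t_j\leq2/j$, in both cases we have
\begin{equation}
K_j\geq j^2,\qquad\frac{\log K_{j+1}}{\log K_j}\to1,\qquad e_j\leq C_mK_j^{-m}\quad\text{for all }m. \tag{3.3}
\end{equation}

Fix $\chi_0\in C_c^\infty(\omega)$ equal to $1$ on $\omega'$, and put $\omega''=\supp\chi_0$. Let $\chi_j$ be the product of $\chi_0$ with a function of time that equals $1$ on $I_j'$ and vanishes near the endpoints of $I_j$. We choose it so that $\|\chi_j\|_{C^m}\leq C_mK_j^m$. Throughout the proof $\mu_0=0$, and the constants do not depend on $j$.

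\subparagraph{Step 1.}
We reduce the error on one interval. We claim that there are numbers $r_j\geq0$, with $r_j\leq C_mK_j^{-m}$ for all $m$, such that the following holds for all large $j$. If $h_0$ is smooth and
\[
|h_0|_2\leq\delta,\qquad0<\delta\leq K_j^{-10},
\]
then (1.7) has a smooth solution on $I_j$ with $h(t_j)=h_0$, with $p-1$ and $\mu$ supported in $\supp\chi_j$, and with
\begin{gather}
|h(t_{j+1})|_2\leq K_j^{-1}\delta+r_j, \tag{3.4}\\
\|h\|_{2,I_j}\leq C(\delta^{1/2}+e_j),\qquad|X|\leq C, \tag{3.5}\\
\|p-1\|_{C^m}+\|\mu\|_{C^m}\leq C_mK_j^{18m+1}\delta^{1/2}. \tag{3.6}
\end{gather}

We write $I$, $K$, $e$ for $I_j$, $K_j$, $e_j$. Let $v$ be the control of Proposition 2.1 for the datum $h_0$, and let $y_v$ be the corresponding state. We choose
\[
\eps^2=C_*K\delta,\qquad\lambda=K^6,\qquad\chi=\chi_j ,
\]
where $C_*\geq1$ is fixed so large that (2.2) implies $|v|\leq r_0\eps^2$. Then (2.5) holds with a sequence $(A_m)$ independent of $j$, $\delta$ and $h_0$. For large $j$ we have $K\geq C_*$, and hence $\eps\leq K^{-4}$. We define $p$ and $\mu$ by (2.6), and (3.6) follows from (2.7).

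The solution to (3.1) is $y=y_v+w+y_E$. Here $w$ is as in Proposition 2.3, and $y_E$ has source $-E$ and zero initial datum. By (1.9), (2.2), (2.7) and (2.8),
\[
\|y_v\|_{2,I}+\|\mu\|_I\leq CK\eps^2,\qquad\|w\|_{2,I}+\|p-1\|_I\leq C\eps K^{-3},\qquad\|y_E\|_{2,I}\leq Ce .
\]
As $K\eps^2\leq\eps K^{-3}$, we get $\ell\leq C(\eps K^{-3}+e)$, which is below $c_0$ for large $j$. Proposition 3.1 provides a smooth solution $h$ with
\[
\|h\|_{2,I}\leq C(\eps K^{-3}+e),\qquad\|h-y\|_{2,I}\leq C(\eps^2K^{-6}+e^2).
\]
Together with $|dp|\leq C\eps$, this gives (3.5). Finally, $y_v(t_{j+1})=0$, so (2.9) yields, for every $m$,
\[
|h(t_{j+1})|_2\leq C\eps^2K^{-3}+C_mK^{-m}+Ce .
\]
The first term equals $CC_*K^{-2}\delta$, which is at most $K^{-1}\delta$ for large $j$. Thus (3.4) holds with
\[
r_j=\inf_mC_mK_j^{-m}+Ce_j ,
\]
and this sequence has the required decay by (3.3).

\subparagraph{Step 2.}
We iterate the construction. By (3.3), we can fix $j_0$ so large that, for all $j\geq j_0$, Step 1 applies and
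\[
r_j\leq K_j^{-11},\qquad2K_j^{-11}\leq K_{j+1}^{-10}.
\]
We also require $C(T-t_{j_0})\leq d$, with the constant $C$ of (3.5). Define
\[
t_*=t_{j_0},\qquad\delta_*=\delta_{j_0}=K_{j_0}^{-10},\qquad\delta_{j+1}=K_j^{-1}\delta_j+r_j .
\]
By induction, $0<\delta_j\leq K_j^{-10}$ for all $j\geq j_0$. Starting from $h_*$, we can therefore apply Step 1 successively on all the intervals $I_j$, with $\delta=\delta_j$. We obtain a solution $(h,p,\mu)$ on $[t_*,T)$ with $|h(t_j)|_2\leq\delta_j$, and the bound on $X$ holds. The solution is smooth across each $t_j$. Indeed, $p=1$ and $\mu=0$ near that time, and the equation determines the time derivatives of $h$.

The errors decay faster than any power of $K_j$. To see this, fix $m$ and set $x_j=K_j^m\delta_j$. By (3.3), for large $j$,
\[
x_{j+1}=\frac{K_{j+1}^m}{K_j^{m+1}}\,x_j+K_{j+1}^mr_j\leq\frac12x_j+1 .
\]
Hence $(x_j)$ is bounded, that is,
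\begin{equation}
\sup_{j\geq j_0}K_j^m\delta_j<\infty\quad\text{for all }m. \tag{3.7}
\end{equation}

\subparagraph{Step 3.}
We prove smoothness at the final time. By (3.6) and (3.7), all derivatives of $p-1$ and $\mu$ tend to zero uniformly as $t\to T$. These functions thus extend smoothly to $[t_*,T]\times M$ and are flat at $T$.

By (3.3), (3.5) and (3.7), the series $\sum_j\|h\|_{2,I_j}$ converges. Setting $h(T)=0$, we deduce that $\|h\|_{2,[t_*,T]}<\infty$. So $h$ solves (1.7) on the closed interval, with smooth coefficients $p$ and $\mu$. By (T3), it is smooth on $[t_*,T]\times M$. \hfill$\square$

\medskip

\noindent\textbf{Proof of Theorem 1.1.} The relations $\partial_t\bar g=-2\Ric(\bar g)$ and $\bar g(T)=g_1$ determine recursively a formal power series in $t-T$, whose coefficients are smooth tensors on $M$. By Borel's lemma, it is the Taylor series at $T$ of a smooth path of symmetric tensors. This path is positive definite near $t=T$. After modifying it away from $T$, we obtain a reference path on $[0,T]$ with $\bar g(T)=g_1$ and with defect flat at $T$. Let $t_*$ and $\delta_*$ be given by Theorem 3.3 in case (A), with $d=1$.

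By Proposition 3.2, there is a trajectory on $[0,t_*]$ from $g_0$ to $\Psi_1^*g'$, where $|g'-\bar g(t_*)|_2\leq\delta_*$. By Theorem 3.3 with $h_*=g'-\bar g(t_*)$ and by Lemma 1.4, there is a trajectory on $[t_*,T]$ from $g'$ to $\Psi_2^*g_1$. Formula (1.6) shows that its control vanishes near $t_*$ and is flat at $T$. We pull back the second trajectory by $\Psi_1$ and join it to the first. The final state is $(\Psi_2\circ\Psi_1)^*g_1$. \hfill$\square$

\medskip

\noindent\textbf{Proof of Theorem 1.2.} It suffices to find a control that vanishes near $t=0$, is flat at $t=T$, and is supported in space in a compact subset of $\omega$. Indeed, one can apply this on $[0,T/2]$ and continue with $u=0$ and $g=\Psi^*\bar g$.

We take $\bar g$ as reference path, so that $E=0$ and case (B) holds. Choose $d>0$ such that the closed $2d$-neighborhood of $\omega''$ lies in $\omega$, and let $t_*$, $\delta_*$ be given by Theorem 3.3.

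On $[0,t_*]$ we set $p=1$, $\mu=0$ and $h(0)=g_0-\bar g(0)$. If $\delta$ is small, (1.9) and Proposition 3.1 give a solution of (1.7) with $\|h\|_{2,[0,t_*]}\leq C\delta$. Decreasing $\delta$ if necessary, we have
\[
|h(t_*)|_2\leq\delta_*,\qquad\int_0^{t_*}\sup_M|X|\,dt\leq d .
\]
We continue on $[t_*,T]$ with the solution of Theorem 3.3, and apply Lemma 1.4 on $[0,T]$. This gives a trajectory from $g_0$ to $\Psi_T^*\bar g(T)$. The function $u_0$ vanishes outside $\omega''$, and $\Psi_t$ moves each point by at most $2d$. Hence $u=u_0\circ\Psi_t$ vanishes outside the closed $2d$-neighborhood of $\omega''$. By (1.6), it also vanishes near $t=0$ and is flat at $T$. \hfill$\square$

\medskip

\noindent\textbf{Proof of Corollary 1.3.} Let $(g,u)$ be a trajectory on $[0,T]$. The function $t\mapsto\mathcal F(g(t))$ is Lipschitz. Fix $t<T$, and let $\tilde g(s)$ be the Ricci flow starting from $g(t)$. By (1.1),
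\[
g(t+s)=e^{su(t)}\tilde g(s)+O(s^2)\quad\text{in }C^m(M),\text{ as }s\downarrow0 .
\]
Therefore
\[
\mathcal F(g(t+s))=\mathcal F(\tilde g(s))+O(s^2)\geq\mathcal F(g(t))+O(s^2),
\]
so $\mathcal F$ is nondecreasing along every trajectory. By Theorem 1.1, $\mathcal F(g_0)\leq\mathcal F(g_1)$ for all metrics $g_0$ and $g_1$, and $\mathcal F$ is constant. \hfill$\square$

\section{Appendix}

For completeness, we prove the two classical lemmas used above in the form that we need.

\medskip

\noindent\textbf{Lemma A1} (cf. \cite{Nas})\textbf{.} \textit{There exist $\psi_1,\dots,\psi_J\in C^\infty(M)$, $r_0>0$ and smooth positive functions $b_k(t,x,S)$, defined for $(t,x)\in[0,T]\times M$ and for symmetric forms $S$ on $T_xM$ with $|S|\leq r_0$, such that} (2.4) \textit{holds.}

\medskip

\noindent\textbf{Proof.} Every positive definite form lies in the interior of a convex cone generated by finitely many squares of covectors, and this property is stable under small perturbations. By compactness, we can choose the $\psi_k$ so that, for all $(t,x)$, the form $\bar g(t,x)$ is interior to the cone generated by the tensors $d\psi_k\otimes d\psi_k$ at $x$.

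The linear map $\Lambda_xc=\sum_kc_k\,d\psi_k\otimes d\psi_k$ is then onto, so it has a right inverse $\Lambda_x^+$ depending smoothly on $x$. At any given point we have $\bar g=\Lambda c^0$ for some $c^0$ with positive entries. Near that point, $c^0+\Lambda^+(\bar g-\Lambda c^0)$ is a smooth solution of $\Lambda c=\bar g$ with positive entries. A partition of unity gives a global smooth solution $c(t,x)$ with positive entries. We take $b_k=(c_k+(\Lambda^+S)_k)^{1/2}$, with $r_0$ small. \hfill$\square$

\medskip

The next lemma is the Carleman estimate of Fursikov and Imanuvilov \cite{FI}, written for a time dependent metric on a closed manifold. In its statement and proof, gradients, Laplacians and volumes refer to $\bar g(t)$.

\medskip

\noindent\textbf{Lemma A2.} \textit{Let $\omega_0\subset M$ be open and nonempty. There exist a smooth function $\varphi<0$ on $M$ and constants $s_0,C\geq1$ with the following property. Let $I=[t_-,t_+]\subset[0,T]$ have length $\tau\leq1$, let $s\geq s_0$, and put}
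\[
\sigma(t)=\frac{s\tau}{(t-t_-)(t_+-t)} .
\]
\textit{Then every $f\in C^\infty(I\times M)$ satisfies}
\[
\int_I\!\int_Me^{2\sigma\varphi}\big(\sigma|\nabla f|^2+\sigma^3f^2\big)\leq C\int_I\!\int_Me^{2\sigma\varphi}|\partial_tf+\Delta f|^2+C\int_I\!\int_{\omega_0}e^{2\sigma\varphi}\sigma^3f^2 .
\]

\noindent\textbf{Proof.} Take a nonempty open set $\omega_1\Subset\omega_0$. Since $M$ is connected, there is a Morse function $\eta$ whose critical points all lie in $\omega_1$. Set
\[
\varphi=e^{\nu\eta}-1-\max_Me^{\nu\eta},\qquad\varrho=\nu^2e^{\nu\eta}|\nabla\eta|^2 .
\]
We have $\nabla^2\varphi=e^{\nu\eta}(\nu^2d\eta\otimes d\eta+\nu\nabla^2\eta)$. So, for a fixed large $\nu$, there is $c>0$ such that on $[0,T]\times(M\setminus\omega_1)$
\begin{equation}
2\nabla^2\varphi+\varrho\,\bar g\geq c\,\bar g,\qquad2\nabla^2\varphi(\nabla\varphi,\nabla\varphi)-\varrho|\nabla\varphi|^2\geq c . \tag{4.1}
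\end{equation}
We also note that $\sigma\geq4s$, $|\sigma'|\leq\sigma^2/s$ and $|\sigma''|\leq3\sigma^3/s^2$.

Put $w=e^{\sigma\varphi}f$, $V=\sigma^2|\nabla\varphi|^2-\sigma'\varphi$ and $\mathcal E=\sigma|\nabla w|^2+\sigma^3w^2$. Then
\begin{equation}
e^{\sigma\varphi}(\partial_tf+\Delta f)=P_1w+P_2w+\sigma\varrho w, \tag{4.2}
\end{equation}
where
\[
P_1w=\Delta w+Vw,\qquad P_2w=\partial_tw-\sigma Zw,\qquad Zw=2\langle\nabla\varphi,\nabla w\rangle+(\Delta\varphi+\varrho)w .
\]
Integration by parts on $M$ gives
\begin{align*}
-\int_M\Delta w\,Zw&=\int_M\Big((2\nabla^2\varphi+\varrho\,\bar g)(\nabla w,\nabla w)-\tfrac12\Delta(\Delta\varphi+\varrho)\,w^2\Big),\\
-\int_MVw\,Zw&=\int_M\big(\langle\nabla V,\nabla\varphi\rangle-\varrho V\big)w^2 .
\end{align*}
The coefficient in the last integral equals
\[
\sigma^2\big(2\nabla^2\varphi(\nabla\varphi,\nabla\varphi)-\varrho|\nabla\varphi|^2\big)+O(\sigma^2/s).
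\]
Since $w$ vanishes to infinite order at $t_\pm$, integration by parts in space and time also gives
\[
\Big|\int_I\!\int_MP_1w\,\partial_tw\Big|\leq C\int_I\!\int_M\big(|\nabla w|^2+(|V|+|\partial_tV|)w^2\big)\leq\frac Cs\int_I\!\int_M\mathcal E .
\]
Collecting these relations and using (4.1), we obtain
\[
\int_I\!\int_MP_1w\,P_2w\geq\Big(c-\frac Cs\Big)\int_I\!\int_M\mathcal E-C\int_I\!\int_{\omega_1}\mathcal E .
\]
By (4.2), it follows for large $s$ that
\begin{equation}
\int_I\!\int_M\big(|P_1w|^2+\mathcal E\big)\leq C\int_I\!\int_Me^{2\sigma\varphi}|\partial_tf+\Delta f|^2+C\int_I\!\int_{\omega_1}\mathcal E . \tag{4.3}
\end{equation}

It remains to remove the gradient from the last term. We multiply $P_1w$ by $\sigma\vartheta^2w$, where $\vartheta\in C_c^\infty(\omega_0)$ equals $1$ on $\omega_1$, and integrate over $M$. This yields
\[
\int_{\omega_1}\sigma|\nabla w|^2\leq\int_{\omega_0}\big(\sigma^{-1}|P_1w|^2+C\sigma^3w^2\big).
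\]
For large $s$, the term containing $P_1w$ is absorbed by the left-hand side of (4.3). Since $e^{2\sigma\varphi}(\sigma|\nabla f|^2+\sigma^3f^2)\leq C\mathcal E$, the lemma follows. \hfill$\square$

\end{document}
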